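\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\tb}{\overline{\vartheta}}
\DeclareMathOperator{\spl}{sp}
\DeclareMathOperator{\Tr}{Tr}

\title{Adaptive guessing, multicolor Ramsey numbers,\\
and locally bipartite subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steiner proved that, for odd $g\ge5$, every graph of chromatic number at least
$\exp^{((g-3)/2)}(k^{3+o(1)})$ has a subgraph of chromatic number at least $k$
and odd-girth at least $g$. We lower the exponent $3$ to $2$. The main step is
the bound $R_k(C_3)\ge k^{k/2-o(k)}$ for the $k$-color Ramsey number of the
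triangle, which improves OpenAI's bound $k^{k/3-o(k)}$. We obtain the same
improvement of the exponent for every odd cycle. For the fractional chromatic
number, the Hall ratio and the strict vector chromatic number, we replace
Steiner's tower by a polynomial. The polynomial bound is optimal up to a constant
factor for the last parameter, and up to logarithmic factors for the first two
when $g=5$.
\end{abstract}

\section{Introduction}

The \emph{odd-girth} of a graph is the length of its shortest odd cycle. For a
graph parameter $f$ and odd $g\ge5$, let $h_g^f(k)$ be the least integer such
that every finite graph $G$ with $f(G)\ge h_g^f(k)$ has a subgraph $G'$ of
odd-girth at least $g$ with $f(G')\ge k$. Write $h_g=h_g^\chi$. Put
$\cO_p=\{C_3,C_5,\dots,C_{2p+1}\}$, and let $R_k(\cO_p)$ be the least $n$ such that
every $k$-coloring of the edges of $K_n$ has a monochromatic member of $\cO_p$.
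We write $\log$ for the natural logarithm and $\lg$ for $\log_2$. A superscript
$(i)$ denotes $i$-fold iteration.

\subsection*{Previous results}

R\"odl~\cite{Rodl} proved that $h_5(k)$ is finite. Mohar and Wu~\cite{MW} proved
the same for the fractional chromatic number $\chi_f$, and conjectured that
$h_g(k)$ is finite for every odd $g$. Steiner~\cite[Theorem~1.3]{Steiner} proved
their conjecture: for fixed $g$ and $\varepsilon>0$, and large $k$,
\begin{equation}\label{eq:oldh}
 h_g(k)\le \exp^{((g-3)/2)}\bigl(k^{3+\varepsilon}\bigr).
\end{equation}
The analogous conjecture of Erd\H os and Hajnal for girth has since been
disproved by Kohlmeyer and Kruer; see Nguyen and Walczak~\cite{NW}.

Steiner calls a nonnegative graph parameter $f$ \emph{$\chi$-amenable} if
\begin{itemize}
\item $f(G_1\cup G_2)\le f(G_1)f(G_2)$ for graphs on the same vertex set, and
\item there is a constant $A\ge1$ such that every graph $G$ has a subgraph $G'$
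with $f(G')\ge f(G)/A$ and $\chi(G')\le Af(G')$.
\end{itemize}
He proved \eqref{eq:oldh} for every such parameter, and showed that $\chi_f$, the
Hall ratio $\rho$ and the strict vector chromatic number $\tb$ are
$\chi$-amenable~\cite[Theorems~1.5 and~1.6]{Steiner}. These results rest on the
bounds
\begin{equation}\label{eq:oldR}
 R_k(C_3)\ge\Bigl(\frac{ck^{1/3}}{\log k}\Bigr)^k,
 \qquad
 R_k(\cO_p)\ge(\log^{(p-1)}k)^{k/3-o(k)},
\end{equation}
due to OpenAI~\cite{OpenAI} and Steiner~\cite[Theorem~1.7]{Steiner},
respectively. To our knowledge, \eqref{eq:oldh}, its versions for $\chi_f$,
$\rho$ and $\tb$, and \eqref{eq:oldR} are the best previous bounds. The classical
upper bound for triangles is $R_k(C_3)=O(k!)$.

\subsection*{New results}

\begin{theorem}\label{thm:ramsey}
For all sufficiently large $k$,
\[
 R_k(C_3)\ge\Bigl(\frac{\sqrt k}{2^{14}(\log k)^3}\Bigr)^k .
\]
For every fixed $p\ge1$, we have
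$R_k(C_{2p+1})\ge R_k(\cO_p)\ge(\log^{(p-1)}k)^{k/2-o(k)}$.
\end{theorem}

\begin{theorem}\label{thm:main}
For every odd $g\ge5$ there is a constant $C$ such that, for all large $k$,
\[
 h_g(k)\le\exp^{((g-3)/2)}\bigl(Ck^2(\log k)^7\bigr).
\]
For every $\chi$-amenable parameter $f$, the same bound holds for $h_g^f(k)$
with $(\log k)^8$ in place of $(\log k)^7$.
\end{theorem}

\begin{theorem}\label{thm:poly}
Fix an odd $g\ge5$.
\begin{enumerate}
\item[(a)] For $f\in\{\chi_f,\rho\}$ we have
$h_g^f(k)=O\bigl(k^{g-3}(\log k)^{g-2}\bigr)$. Moreover, $h_5^f(k)=k^{2+o(1)}$.
\item[(b)] We have $h_g^{\tb}(k)=\Theta(k^{g-2})$.
\end{enumerate}
\end{theorem}

Steiner asked whether $h_g$ is polynomially
bounded~\cite[Question~5.1]{Steiner}. Theorem~\ref{thm:poly} answers the analogous
question for his other three parameters. For $\chi$ itself we do not lower the
height of the tower, and his question remains open.

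\subsection*{The new idea}

We use the framework of~\cite{OpenAI}, as presented in~\cite{Steiner}. Vertices
are split recursively into blocks indexed by palettes of colors. Every vertex
has one of $H$ labels for each color, and edges between blocks are colored by
means of a hat guessing strategy. That strategy, which comes from Alon,
Ben-Eliezer, Shangguan and Tamo~\cite{ABST}, needs $H^{2+o(1)}$ guesses. There are
$H$ levels, so $H^{3+o(1)}$ colors are used. This is the source of the exponents
in \eqref{eq:oldh} and~\eqref{eq:oldR}.

We observe that an easier game suffices to exclude triangles: the decision to
guess the label $i$ may depend on the positions of all labels smaller than $i$.
We win this game with $H^{1+o(1)}$ guesses, using the halving algorithm from online
learning (see~\cite{Littlestone}). The strategy requires the labels to take
sufficiently many distinct values, and we secure this by choosing the palettes
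at random.

Sections~\ref{sec:guess}--\ref{sec:deduce} prove Theorems~\ref{thm:ramsey}
and~\ref{thm:main} from scratch. Sections~\ref{sec:frac} and~\ref{sec:theta} prove
Theorem~\ref{thm:poly} by a different method that does not use multicolor Ramsey
numbers.

\section{The guessing game}\label{sec:guess}

In Sections~\ref{sec:guess}--\ref{sec:deduce}, $L$ is a sufficiently large integer
and
\[
 H=2^L,\qquad m=L^2,\qquad r=2HL\le H^2 .
\]
For a vector $y$ with entries in $[H]$, let $y\wedge i$ be the vector with entries
$\min(y_d,i)$. Knowing $y\wedge i$ is the same as knowing the sets
$y^{-1}(1),\dots,y^{-1}(i-1)$. Call a function
$\sigma\colon[H]^n\to[H]\cup\{\infty\}$ \emph{predictable} if, for every $i\in[H]$,
\[
 \sigma(y)=i\quad\text{and}\quad y'\wedge i=y\wedge i
 \qquad\Longrightarrow\qquad \sigma(y')=i .
\]
A \emph{strategy of length $n$} consists of a map $\varphi\colon[H]^n\to[H]^n$ and
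a predictable function $\sigma_{x,d}$ for each $x\in[H]^n$ and $d\in[n]$. It
\emph{wins} on $(x,y)\in[H]^n\times[H]^n$ if there is $d\in[n]$ with
\[
 x_d=\varphi(y)_d\qquad\text{or}\qquad y_d=\sigma_{x,d}(y).
\]
It is \emph{static} if every $\sigma_{x,d}$ is a constant function. Static
strategies correspond to ordinary hat guessing on $K_{n,n}$.

The first two lemmas are known in essence~\cite{ABST,OpenAI}. We include their
short proofs.

\begin{lemma}\label{lem:code}
Let $\cM$ be a set with $|\cM|\le e^{n/(2H)}$. There is a map
$F\colon\cM\to[H]^n$ such that, for every $x\in[H]^n$, the list
\[
 \cL(x)=\{\mu\in\cM: F(\mu)_d\ne x_d\text{ for all }d\in[n]\}
\]
has fewer than $r$ elements.
\end{lemma}

\begin{proof}
Choose $F$ uniformly at random. The probability that some list has at least $r$
elements is at most
$H^n|\cM|^r(1-1/H)^{nr}\le H^ne^{-nr/(2H)}=(2/e)^{Ln}<1$.
\end{proof}

\begin{lemma}\label{lem:static}
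If $n\ge4H^2L^2$, some static strategy of length $n$ wins on every pair.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:code} to $\cM=[H]^r$, which has size at most
$e^{Lr}\le e^{n/(2H)}$. Put $\varphi(y)=F(y_1,\dots,y_r)$. Enumerate $\cL(x)$ as
$z^1,\dots,z^\ell$, where $\ell<r$. Let $\sigma_{x,d}$ be the constant $z^d_d$ for
$d\le\ell$, and $\infty$ for $d>\ell$. If $x_d\neq\varphi(y)_d$ for all $d$, then
$(y_1,\dots,y_r)=z^d$ for some $d\le \ell$, and so $y_d=\sigma_{x,d}(y)$.
\end{proof}

The \emph{groups} of $[n]$ are the $\lfloor n/m\rfloor$ disjoint intervals
$\{1,\dots,m\},\{m+1,\dots,2m\},\dots$ of length $m$. Call $y\in[H]^n$
\emph{diverse} if it takes more than $4L$ distinct values on some group. The next
lemma is the key new step.

\begin{lemma}\label{lem:adaptive}
If $2HL^3\le n\le H^2$, some strategy of length $n$ wins on every pair $(x,y)$ in
which $y$ is diverse.
\end{lemma}

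\begin{proof}
Let $\cM$ be the set of pairs $(B,z)$, where $B$ is a group and $z\in[H]^B$. Then
\[
 |\cM|\le H^{m+2}=2^{L^3+2L}\le e^{L^3}\le e^{n/(2H)},
\]
so we may take $F$ from Lemma~\ref{lem:code}. For each diverse $y$, fix a group
$B(y)$ on which $y$ takes more than $4L$ values, and put
$\varphi(y)=F(B(y),y|_{B(y)})$. Define $\varphi$ arbitrarily on other vectors.

Fix $x$. We define the functions $\sigma_{x,d}$ separately on each group $B$. Given
any $y\in[H]^n$, put
\[
 \cL_i=\{z\in[H]^B:(B,z)\in\cL(x),\ z\wedge i=(y|_B)\wedge i\}
 \qquad(1\le i\le H+1).
\]
Initially all coordinates of $B$ are \emph{unused}. At each time $i=1,\dots,H$,
apply the following rule.
\begin{quote}
Suppose there is a set $E\subseteq B$ such that $z^{-1}(i)=E$ for more than half of
the $z\in\cL_i$, and that $E$ has an unused coordinate. Take the least unused
$d\in E$, set $\sigma_{x,d}(y)=i$, and declare $d$ used. Otherwise do nothing.
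\end{quote}
Set $\sigma_{x,d}(y)=\infty$ if $d$ is never used or lies in no group. The run up to
and including time $i$ depends on $y$ only through $y\wedge i$. Hence every
$\sigma_{x,d}$ is predictable.

Suppose that $y$ is diverse and that the strategy does not win on $(x,y)$.
Consider the run on $B=B(y)$. Since $x_d\ne\varphi(y)_d$ for all $d$, we have
$y|_B\in\cL_i$ for every $i$. Put $Y_i=\{d\in B:y_d=i\}$, so that
\[
 \cL_{i+1}=\{z\in\cL_i:z^{-1}(i)=Y_i\}.
\]
Call $i\in[H]$ a \emph{halving time} if $|\cL_{i+1}|\le|\cL_i|/2$. Since
$|\cL_1|\le H^2$ and $\cL_{H+1}\ne\emptyset$, there are at most $2L$ halving times.

If a coordinate $d$ is used at time $i$, then $y_d\ne i$, because the strategy does
not win. The majority set $E$ therefore differs from $Y_i$, and $i$ is a halving
time. At most one coordinate is used at each time, so at most $2L$ coordinates of
$B$ are ever used.

Now suppose that $Y_i\neq\emptyset$ and that $i$ is not a halving time. Then $Y_i$
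is the majority set at time $i$, and no coordinate is used at time $i$. So all
coordinates of $Y_i$ were used earlier. The sets $Y_i$ are disjoint, so this happens
for at most $2L$ values of $i$.

Altogether $Y_i\ne\emptyset$ for at most $4L$ values of $i$. This contradicts the
choice of $B(y)$.
\end{proof}

\section{The colorings}\label{sec:color}

We use the color set $[t]\times[H]$, and call the sets $\{a\}\times[H]$ its
\emph{rows}. A \emph{palette} is a set containing exactly one color from each row.
A \emph{word} is a map $v\colon[t]\times[H]\to[H]$ that is a bijection on each row.
Equivalently, it is an ordered partition of the colors into palettes
$v^{-1}(1),\dots,v^{-1}(H)$. We call $v(c)$ the \emph{label} of $v$ in color $c$. If
$Z$ is a subset of a palette, $v|_Z$ denotes the vector of labels $v(c)$, $c\in Z$,
listed in the order of the rows.

The \emph{splitting level} $\spl(u,v)$ of two distinct words is the least $j$ with
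$u^{-1}(j)\ne v^{-1}(j)$. Thus $u\wedge i=v\wedge i$ if and only if $\spl(u,v)\ge i$.

\begin{lemma}\label{lem:words}
Let $s\ge m$ and $t\ge sL$ be integers. There is a set $X$ of at least
$(H/(2^{11}L))^{Ht}$ words with the following property. For all distinct
$u,v\in X$, if $j=\spl(u,v)$, $P=u^{-1}(j)$ and $Q=v^{-1}(j)$, then
\begin{equation}\label{eq:good}
 |P\setminus Q|\ge s\qquad\text{and}\qquad v|_{P\setminus Q}\text{ is diverse.}
\end{equation}
\end{lemma}

\begin{proof}
A group can be filled using at most $4L$ distinct values in at most
$H^{4L}(4L)^m=(64L)^m$ ways. Hence $[H]^n$ contains at most $H^m(64L)^n$ vectors
that are not diverse.

Put $\ell_j=H-j+1$. Take a rooted tree of depth $H$ in which each node of depth
$j-1$ has
\[
 N_j=\bigl\lceil(\ell_j/(512L))^t\bigr\rceil
\]
children. Working down from the root, give each node of depth $j\ge1$ a palette,
chosen uniformly from the $\ell_j^{\,t}$ palettes disjoint from those of its
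ancestors. Each choice uses fresh randomness. The palettes on the path to a leaf
form a word $v$, in which $v^{-1}(j)$ is the palette at depth $j$.

Fix a leaf and condition on its word $v$. Consider the node of depth $j$ on its
path, with palette $Q=v^{-1}(j)$, and a sibling of this node, with palette $P$. Then
$P$ is uniform among the $\ell_j^{\,t}$ palettes contained in $\{c:v(c)\ge j\}$.
Moreover, $P$ is determined by the set of rows in which it differs from $Q$,
together with the vector $v|_{P\setminus Q}$. So the number of palettes $P$ that
violate \eqref{eq:good} is at most
\[
 2^t\max\{H^s,\,H^m(64L)^t\}\le2^tH^s(64L)^t\le(256L)^t ,
\]
where we used $H^s=2^{sL}\le2^t$.

Call the leaf \emph{bad} if \eqref{eq:good} fails for some $j$ and some such sibling.
The probability of this is at most
\[
 \sum_{j=1}^H(N_j-1)\Bigl(\frac{256L}{\ell_j}\Bigr)^t\le H2^{-t}\le\frac12 .
\]
Fix an outcome in which at most half of the leaves are bad, and let $X$ consist of
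the words of the other leaves.

Suppose that the paths to two of these leaves first differ at depth $j$. Their
palettes at depth $j$ satisfy \eqref{eq:good}, in both orders, and in particular are
distinct. So the two words are distinct, have splitting level $j$, and have the
required property. Finally,
\[
 |X|\ge\frac12\prod_{j=1}^HN_j\ge\frac{(H!)^t}{2(512L)^{Ht}}
 \ge\frac12\Bigl(\frac H{512eL}\Bigr)^{Ht}\ge\Bigl(\frac H{2^{11}L}\Bigr)^{Ht}.
 \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coloring}
Let $s,t,X$ be as in Lemma~\ref{lem:words}. Suppose that for every $s\le n\le t$ we
are given a strategy of length $n$ that wins whenever $y$ is diverse. Then the edges
of the complete graph on $X$ can be colored from $[t]\times[H]$ so that the
following hold.
\begin{enumerate}
\item[(A)] If $uv$ has color $c$, then $u(c)\ne v(c)$ and
$\spl(u,v)=\min\{u(c),v(c)\}$.
\item[(B)] If $wv$ and $wv'$ have color $c$ and $w(c)<v(c)<v'(c)$, then
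$\spl(v,v')<v(c)$. If the strategies are static, then even $\spl(v,v')\le w(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a linear order on all palettes. Consider an edge whose ends have splitting
level $j$. Name the ends $u,v$ so that $P=u^{-1}(j)$ precedes $Q=v^{-1}(j)$. In the
order of the rows, write
\[
 P\setminus Q=\{c_1,\dots,c_n\},\qquad Q\setminus P=\{c'_1,\dots,c'_n\},
\]
and put $x=u|_{Q\setminus P}$ and $y=v|_{P\setminus Q}$. By \eqref{eq:good}, we have
$s\le n\le t$ and $y$ is diverse, so the strategy of length $n$ wins on $(x,y)$.
If $x_d=\varphi(y)_d$ for some $d$, choose such a $d$ and color $uv$ with $c'_d$.
Otherwise choose $d$ with $y_d=\sigma_{x,d}(y)$ and color $uv$ with $c_d$.

The chosen color has label $j$ in exactly one of $u$ and $v$. Since
$u\wedge j=v\wedge j$, its label in the other word exceeds $j$. This proves (A).

For (B), put $j=w(c)$ and $i=v(c)$. If $\spl(v,v')\le j$, both claims hold. So assume
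$\spl(v,v')>j$, which gives $v^{-1}(j)=(v')^{-1}(j)$. By (A) we have
$\spl(w,v)=\spl(w,v')=j$. Thus the two edges were colored using the same palettes
$P,Q$ and the same strategy. The color $c$ lies in the palette $w^{-1}(j)$.

Suppose that $w^{-1}(j)=Q$. Then $c=c'_d$ for some $d$, and both edges use the
vector $y=w|_{P\setminus Q}$. Hence $v(c)=\varphi(y)_d=v'(c)$, a contradiction.

So $w^{-1}(j)=P$. Then $c=c_d$ for some $d$, and both edges use the vector
$x=w|_{Q\setminus P}$. With $y=v|_{P\setminus Q}$ and $y'=v'|_{P\setminus Q}$, we get
\[
 \sigma_{x,d}(y)=v(c)=i,\qquad \sigma_{x,d}(y')=v'(c)\ne i .
\]
This is impossible for a static strategy, which proves the second claim. In
general, predictability forces $y\wedge i\ne y'\wedge i$. Hence
$v\wedge i\ne v'\wedge i$, that is, $\spl(v,v')<i$.
\end{proof}

\begin{proposition}\label{prop:triangle}
If $2HL^4\le t\le H^2$, then $R_{Ht}(C_3)>(H/(2^{11}L))^{Ht}$.
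\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:coloring} with $s=2HL^3$ and the strategies of
Lemma~\ref{lem:adaptive}. Suppose that there is a triangle of color $c$. By (A), its
vertices can be named $w,v,v'$ so that $w(c)<v(c)<v'(c)$. Applying (A) to $vv'$ gives
$\spl(v,v')=v(c)$, which contradicts (B).
\end{proof}

Call an edge-coloring \emph{$p$-good} if it has no monochromatic member of $\cO_p$.
Equivalently, it has no monochromatic closed walk of odd length at most $2p+1$. The
next proposition is Steiner's amplification step~\cite[Lemma~3.3]{Steiner}, restated
and proved with our parameters.

\begin{proposition}\label{prop:amplify}
If $K_H$ has a $p$-good coloring with $q$ colors, then a complete graph on at least
$(H/(2^{11}L))^{H^4}$ vertices has a $(p+1)$-good coloring with $qH^4$ colors.
\end{proposition}

\begin{proof}
Let $\kappa$ be the given coloring, on the vertex set $[H]$. Apply
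Lemma~\ref{lem:coloring} with $s=4H^2L^2$, $t=H^3$ and the static strategies of
Lemma~\ref{lem:static}. If $uv$ has color $c$, recolor it with the pair
$(c,\kappa(\{u(c),v(c)\}))$. This is well defined by (A).

Suppose that $v_1\dots v_\ell$ is a monochromatic odd cycle with $\ell\le2p+3$, and
let $c$ be the first coordinate of its color. The labels $v_1(c),\dots,v_\ell(c)$
form a closed walk that is monochromatic under $\kappa$. If two labels coincide, the
walk splits into two closed walks, each of length at least $2$. One of them has odd
length at most $2p+1$, which is impossible. So the labels are distinct.

We may assume that $j=v_1(c)$ is the least label and that $v_2(c)<v_\ell(c)$. By (A),
consecutive vertices of the path $v_2\dots v_\ell$ have splitting level greater than
$j$. Hence $\spl(v_2,v_\ell)>j$. This contradicts the static case of (B).
\end{proof}

\section{Proofs of Theorems~\ref{thm:ramsey} and~\ref{thm:main}}\label{sec:deduce}

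We need two elementary facts. First, a $p$-good $q$-coloring of $K_N$ gives a
$p$-good $qj$-coloring of $K_{N^j}$. To see this, color a pair in $[N]^j$ by its first
differing coordinate together with the color of the pair in that coordinate. We call
this the \emph{product coloring}. Second, for integers $p,J\ge1$ and real $x\ge1$,
\begin{equation}\label{eq:power}
 (\exp^{(p)}x)^J\le\exp^{(p)}(Jx).
\end{equation}
This follows by induction on $p$, since $Jy\le y^J$ for $y\ge2$.

\begin{proposition}\label{prop:base}
For every $p\ge1$ there is a constant $D_p$ with the following property. For every
sufficiently large power of two $b$, there is an integer $q\ge b$ such that
$K_{b^q}$ has a $p$-good $q$-coloring and
\[
 b^q\le\exp^{(p)}\bigl(D_pb^2(\log b)^7\bigr).
\]
\end{proposition}

\begin{proof}
For $p=1$, take the least $L$ with $H/(2^{11}L)\ge b$. Then $L=O(\log b)$ and
$H=O(b\log b)$. Proposition~\ref{prop:triangle} with $t=2HL^4$ gives the claim with
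$q=2H^2L^4=O(b^2(\log b)^6)$.

Suppose that the claim holds for $p$, and apply it to $2b$ to obtain $q_0\ge2b$. Put
$H=(2b)^{q_0}$. Then $L=q_0\lg(2b)\le q_0^2$. So $2^{11}L\le2^{q_0}$, and therefore
$H/(2^{11}L)\ge b^{q_0}$. By Proposition~\ref{prop:amplify}, $K_{b^q}$ has a
$(p+1)$-good coloring with $q=q_0H^4$ colors. Finally, \eqref{eq:power} gives
\[
 \log(b^q)\le H^5\le\exp^{(p)}\bigl(5D_p(2b)^2(\log 2b)^7\bigr),
\]
which proves the claim for $p+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Take the largest $L$ with $2H^2L^4\le k$. For large $k$ we have $k\le9H^2L^4$ and
$L\le\log k$, and $t=\lfloor k/H\rfloor$ satisfies $2HL^4\le t\le H^2$. Also
$Ht\ge k-H$ and $H^H\le2^k$. Proposition~\ref{prop:triangle} now gives
\[
 R_k(C_3)>\Bigl(\frac H{2^{11}L}\Bigr)^{k-H}\ge\Bigl(\frac H{2^{12}L}\Bigr)^{k}
 \ge\Bigl(\frac{\sqrt k}{2^{14}(\log k)^3}\Bigr)^k .
\]
This also proves the second assertion for $p=1$.

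For $p\ge2$, let $b$ be the largest power of two with
$\exp^{(p-1)}(D_pb^2(\log b)^7)\le\sqrt k$. Then $b=(\log^{(p-1)}k)^{1/2-o(1)}$. The
integer $q$ from Proposition~\ref{prop:base} satisfies $q\le\log(b^q)\le\sqrt k$. The
product coloring with $j=\lfloor k/q\rfloor$ gives $R_k(\cO_p)>b^{k-\sqrt k}$, as
required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $p=(g-3)/2$. We use the reduction from~\cite{Steiner}. Suppose that
$\chi(G')\le N$ and that $K_N$ has a $p$-good $q$-coloring. Pull this coloring back
along a homomorphism $G'\to K_N$. Closed walks map to closed walks, so $G'$ is a union
of $q$ spanning subgraphs of odd-girth at least $g$.

For the chromatic number, let $b$ be the power of two with $k\le b<2k$, and take $q$
from Proposition~\ref{prop:base}. If $\chi(G)\ge b^q$, choose $G'\subseteq G$ with
$\chi(G')=b^q$. Write $G'=G_1\cup\dots\cup G_q$ as above. Then
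$b^q\le\prod_i\chi(G_i)$, so $\chi(G_i)\ge b\ge k$ for some $i$. Thus $h_g(k)\le b^q$,
which gives the stated bound.

Now let $f$ be $\chi$-amenable with constant $A$. Let $b$ be the power of two with
$2k\le b<4k$, take $q$ from Proposition~\ref{prop:base}, and put
$J=\lceil\lg(Ak)\rceil$. Suppose that $f(G)>b^{qJ}$. Choose $G'\subseteq G$ such that
$z=Af(G')$ is at least $\max\{f(G),\chi(G')\}$. Let $j\ge J$ be the integer with
$b^{qj}<z\le b^{q(j+1)}$. Using the product coloring, write $G'$ as a union of
$q(j+1)$ spanning subgraphs of odd-girth at least $g$. If $f<k$ on all of them, then
\[
 (2k)^{qj}<z\le Ak^{q(j+1)} .
\]
This gives $2^j<Ak$, contrary to $j\ge J$. Hence $h_g^f(k)\le b^{qJ}+1$. Since
$J=O(\log k)$, the result follows from \eqref{eq:power}.
\end{proof}

\section{Fractional chromatic number and Hall ratio}\label{sec:frac}

For graphs $G,T$ and a map $\tau\colon V(G)\to V(T)$, let $G_\tau$ be the spanning
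subgraph of $G$ formed by the edges $uv$ with $\tau(u)\tau(v)\in E(T)$. Its odd-girth
is at least that of $T$. For Theorem~\ref{thm:poly} we fix one graph $T$ of polynomial
size and choose $\tau$ according to $G$.

For weights $w\colon V(G)\to\mathbb R_{\ge0}$, let $\alpha_w(G)$ be the largest weight
of an independent set. Then $\chi_f(G)$ is the maximum of $w(V(G))/\alpha_w(G)$ over
nonzero $w$, and $\rho(G)$ is the same maximum over nonzero $\{0,1\}$-valued $w$.

Call $T$ \emph{$a$-joined} if any two sets of at least $a$ vertices, not necessarily
disjoint, are joined by an edge. The next lemma is a standard use of the deletion
method in the form given by Krivelevich~\cite{Kriv}.

\begin{lemma}\label{lem:target}
Fix an odd $g\ge5$. For all large $n$ there is an $a$-joined graph on $n$ vertices with
odd-girth at least $g$, where $a=O(n^{1-1/(g-3)}\log n)$.
\end{lemma}

\begin{proof}
Put $\gamma=1/(2e^2g^2)$, $\pi=\gamma n^{-1+1/(g-3)}$,
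$b=\lceil6g\pi^{-1}\log n\rceil$ and $\mu=b^2\pi$. Consider $G(n,\pi)$, and call a cycle
\emph{short} if it has length at most $g-2$.

Fix disjoint $b$-sets $U,W$. By Chernoff's bound, the probability that there are at
most $\mu/2$ edges between them is at most $e^{-\mu/8}$. The expected number of short
cycles with an edge between $U$ and $W$ is at most
\[
 \sum_{\ell=3}^{g-2}b^2n^{\ell-2}\pi^\ell\le g\gamma\mu .
\]
Put $j=\lceil\mu/(2g)\rceil$. The probability that there are $j$ edge-disjoint such
cycles is at most $(g\gamma\mu)^j/j!\le(2eg^2\gamma)^j\le e^{-\mu/(2g)}$.

Since $2n^{2b}e^{-\mu/(2g)}\le2n^{-b}<1$, there is an outcome in which neither event
occurs for any $U,W$. Delete the edges of a maximal family of edge-disjoint short
cycles. No short cycle remains. Between any $U$ and $W$ we delete at most
$(j-1)g<\mu/2$ edges, so an edge remains between them. Any two sets of size $2b$ contain
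disjoint $b$-subsets, so the resulting graph is $2b$-joined.
\end{proof}

In the next proof, ordering the vertices by weight follows Mohar and Wu~\cite{MW}.
Describing an independent set by a small subset is in the spirit of Kleitman and
Winston~\cite{KW}.

\begin{lemma}\label{lem:transfer}
Let $T$ be an $a$-joined graph on $n$ vertices, where $a$ is an integer with
$2\le a\le n$, and put $\varepsilon=a/n$. For every graph $G$ and all weights $w\ge0$
there is $\tau\colon V(G)\to V(T)$ with
\[
 \alpha_w(G_\tau)\le3\varepsilon\,w(V(G))+ea\lg(2/\varepsilon)\,\alpha_w(G).
\]
\end{lemma}

\begin{proof}
Let $V(G)=[N]$ with $w(1)\ge\dots\ge w(N)$, and put $w(N+1)=0$. Given $\tau$, a set
$S\subseteq[N]$ and a vertex $v$, define
\[
 \Lambda_S(v)=\{\tau(u):u\in S,\ u<v,\ uv\in E(G)\}.
\]
If $|\Lambda_S(v)|<a$, let $F_S(v)=\Lambda_S(v)$. Otherwise let $F_S(v)$ be the set of
vertices of $T$ with no neighbor in $\Lambda_S(v)$. In both cases $|F_S(v)|<a$, and
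$F_S(v)$ depends only on $S\cap[v-1]$ and $\tau|_{[v-1]}$. Put
\[
 C(S)=\{v\notin S:\tau(v)\in F_S(v)\}.
\]

\emph{Choosing $\tau$.} The quantity
$Z_j=\sum_{S\subseteq[j]}\varepsilon^{|S|}2^{|C(S)\cap[j]|}$ depends only on
$\tau|_{[j]}$. We have $Z_0=1$ and
\[
 Z_j=\sum_{S\subseteq[j-1]}\varepsilon^{|S|}2^{|C(S)\cap[j-1]|}
 \bigl(\varepsilon+1+\mathbf 1[\tau(j)\in F_S(j)]\bigr).
\]
The average of $Z_j$ over the $n$ values of $\tau(j)$ is at most
$(1+2\varepsilon)Z_{j-1}$. So we can choose $\tau(1),\tau(2),\dots$ in turn so that
$Z_j\le(1+2\varepsilon)^j\le2^{3\varepsilon j}$ for all $j$. For any $S\subseteq[N]$, the
term of $Z_j$ indexed by $S\cap[j]$ then gives
\[
 |C(S)\cap[j]|\le3\varepsilon j+\lg(1/\varepsilon)\,|S\cap[j]| .
\]
Multiply by $w(j)-w(j+1)\ge0$ and sum over $j$ to obtain
\begin{equation}\label{eq:container}
 w(C(S))\le3\varepsilon\,w(V(G))+\lg(1/\varepsilon)\,w(S).
\end{equation}

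\emph{Bounding an independent set.} Let $I$ be independent in $G_\tau$. Start with
$S=\emptyset$ and scan $I$ in increasing order. Add $v$ to $S$ if $|\Lambda_S(v)|<a$ and
$\tau(v)\notin\Lambda_S(v)$. Later additions do not change $\Lambda_S(v)$.

Let $v\in I$ be rejected. If $|\Lambda_S(v)|<a$, then $\tau(v)\in\Lambda_S(v)=F_S(v)$.
If $|\Lambda_S(v)|\ge a$, we again have $\tau(v)\in F_S(v)$, because the independence of
$I$ implies that $\tau(v)$ has no neighbor in $\Lambda_S(v)$. Hence
$I\subseteq S\cup C(S)$.

Let $R$ contain each vertex of $T$ independently with probability $1/a$. The set
\[
 \{v\in S:\tau(v)\in R,\ \Lambda_S(v)\cap R=\emptyset\}
\]
is independent in $G$. It contains each $v\in S$ with probability at least
$a^{-1}(1-1/a)^{a-1}\ge1/(ea)$. Thus $w(S)\le ea\,\alpha_w(G)$. Combining this with
\eqref{eq:container} gives the required bound on $w(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
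Take $n=\lceil K(k\log k)^{g-3}\rceil$, where $K$ is large in terms of $g$. For large
$k$, Lemma~\ref{lem:target} gives an $n$-vertex graph $T$ of odd-girth at least $g$ that
is $a$-joined for $a=\lfloor n/(6k)\rfloor$. Here $1/(12k)\le a/n\le1/(6k)$.

Suppose that $f(G)\ge n\lg(24k)$, and choose weights $w$ attaining $f(G)$.
Lemma~\ref{lem:transfer} gives $\tau$ with
\[
 \alpha_w(G_\tau)\le\frac{w(V(G))}{2k}+\frac{e\,w(V(G))}{6k}\le\frac{w(V(G))}k .
\]
The same weights show that $f(G_\tau)\ge k$. Hence
$h_g^f(k)=O(k^{g-3}(\log k)^{g-2})$.

For the lower bound when $g=5$, note that $f(K_N)=N$, while every triangle-free graph
on at most $N$ vertices has $\rho\le\chi_f\le\chi\le2\sqrt N+1$. Indeed, one can remove
neighborhoods of size at least $\sqrt N$ as color classes for as long as possible, and
color the rest greedily. So $h_5^f(k)=\Omega(k^2)$.
\end{proof}

\section{Strict vector chromatic number}\label{sec:theta}

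Let $\cM_G$ be the set of real positive semidefinite matrices indexed by $V(G)$ that have
unit diagonal and vanish on pairs of distinct nonadjacent vertices. Then
\[
 \tb(G)=\max\{\lambda_{\max}(M):M\in\cM_G\};
\]
see~\cite[Definition~4.3]{Steiner}. We use the following consequence of the theorem of
Marcus, Spielman and Srivastava~\cite[Corollary~1.5]{MSS}. Its use in this context is
due to Steiner.

\begin{lemma}[{\cite[Lemma~4.7]{Steiner}}]\label{lem:paving}
Let $M$ be a real positive semidefinite matrix with unit diagonal, and let $n\ge1$ be an
integer. The index set has a partition into $n$ possibly empty parts such that the
principal submatrix on each part has spectral norm at most $(1+\sqrt{\|M\|/n})^2$.
\end{lemma}

\begin{lemma}\label{lem:theta}
Let $T$ be a $d$-regular graph on $n\ge7$ vertices with least eigenvalue $-\lambda<0$. If
$\tb(G)\ge n$, there is $\tau\colon V(G)\to V(T)$ with $\tb(G_\tau)\ge d/(8\lambda)$.
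\end{lemma}

\begin{proof}
A convex combination of the identity matrix $I$ and an optimal matrix gives $M\in\cM_G$
with $\|M\|=n$. Let $x$ be a unit vector with $x^\top Mx=n$. Take a partition
$V_1,\dots,V_n$ from Lemma~\ref{lem:paving}, and let $D$ be the corresponding
block-diagonal part of $M$. Then $D\preceq4I$.

Choose a uniformly random bijection $\pi\colon[n]\to V(T)$, and let $\tau$ equal $\pi(i)$
on $V_i$. Define $B_{uv}=M_{uv}$ if $\tau(u)\tau(v)\in E(T)$, and $B_{uv}=0$ otherwise.
The expectation of $B$ is $\frac d{n-1}(M-D)$. So we can fix $\pi$ with
\[
 x^\top Bx\ge\frac{d(n-4)}{n-1}\ge\frac d2 .
\]

Let $A_T$ be the adjacency matrix of $T$. Since $I+A_T/\lambda\succeq0$, the matrix with
entries $(I+A_T/\lambda)_{\tau(u)\tau(v)}$ is positive semidefinite. Its entrywise product
with $M$ is $D+B/\lambda$, which is positive semidefinite by the Schur product theorem.
Therefore
\[
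 M'=I+\frac B{4\lambda}\succeq\frac14\Bigl(D+\frac B\lambda\Bigr)\succeq0 .
\]
The matrix $B$ is supported on the edges of $G_\tau$, so $M'\in\cM_{G_\tau}$. Finally,
$x^\top M'x\ge d/(8\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
Write $g-2=2p+1$. For $T$ we use Alon's construction~\cite{Alon}, extended to larger
odd-girth in~\cite{AK}; see also~\cite[Section~3]{KS}. We recall a version of it.

Let $\F$ be a field whose order $Q$ is a large power of two, and let
$\Tr\colon\F\to\F_2$ be the trace. Put
\[
 \gamma(x)=(x,x^3,\dots,x^{4p+1})\in\F^{2p+1},\qquad
 W_i=\{x\ne0:\Tr(x^{4p+3})=i\}\quad(i=0,1).
\]
No nonempty set of at most $4p+2$ nonzero elements satisfies $\sum\gamma(x)=0$. Otherwise,
by squaring, all its power sums of orders $1,\dots,4p+2$ would vanish, contradicting the
nonsingularity of a Vandermonde matrix.

Let $T$ be the Cayley graph on $\F^{2p+1}$ with generators $\gamma(x)+\gamma(y)$, where
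$x\in W_0$ and $y\in W_1$. These generators are distinct and nonzero. In a closed walk of
length $\ell\le2p+1$, every element of $W_0$ must occur an even number of times, so $\ell$
is even. Thus $T$ has odd-girth at least $g$.

The eigenvalues of $T$ are $S_0(\xi)S_1(\xi)$ for $\xi\in\F^{2p+1}$, where
\[
 S_i(\xi)=\frac12\sum_{x\ne0}\bigl(1+(-1)^{i+\Tr(x^{4p+3})}\bigr)
 (-1)^{\Tr(\xi\cdot\gamma(x))}.
\]
Weil's bound~\cite[Theorem~5.38]{LN} states that
$|\sum_{x\in\F}(-1)^{\Tr P(x)}|\le(\deg P-1)\sqrt Q$ for every polynomial $P$ of odd degree.
Hence $S_i(0)=Q/2+O_g(\sqrt Q)$, and $S_i(\xi)=O_g(\sqrt Q)$ for $\xi\ne0$. So $T$ has
$n=Q^{g-2}$ vertices and $d/\lambda=\Omega_g(Q)$. Choose $Q=O_g(k)$ with
$d/(8\lambda)\ge k$. Lemma~\ref{lem:theta} gives $h_g^{\tb}(k)\le n=O_g(k^{g-2})$.

The lower bound comes from complete graphs, by an inequality of Alon and
Kahale~\cite{AK}. Let $G'\subseteq K_N$ have odd-girth at least $g$, and let
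$M\in\cM_{G'}$. There is no closed walk of length $g-2$ in $G'$, so $(M-I)^{g-2}$ has trace
zero. All eigenvalues of $M-I$ are at least $-1$. Hence
$(\lambda_{\max}(M)-1)^{g-2}\le N-1$. Since $\tb(K_N)=N$, it follows that
$h_g^{\tb}(k)>(k-1)^{g-2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, Explicit Ramsey graphs and orthonormal labelings,
\emph{Electron. J. Combin.} 1 (1994), R12.

\bibitem{ABST} N.~Alon, O.~Ben-Eliezer, C.~Shangguan and I.~Tamo, The hat guessing number
of graphs, \emph{J. Combin. Theory Ser. B} 144 (2020), 119--149.

\bibitem{AK} N.~Alon and N.~Kahale, Approximating the independence number via the
$\vartheta$-function, \emph{Math. Program.} 80 (1998), 253--264.

\bibitem{KW} D.~J. Kleitman and K.~J. Winston, On the number of graphs without 4-cycles,
\emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{Kriv} M.~Krivelevich, Bounding Ramsey numbers through large deviation
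inequalities, \emph{Random Structures Algorithms} 7 (1995), 145--155.

\bibitem{KS} M.~Krivelevich and B.~Sudakov, Pseudo-random graphs, in \emph{More Sets,
Graphs and Numbers}, Bolyai Soc. Math. Stud. 15, Springer, 2006, 199--262.

\bibitem{LN} R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge
University Press, 1997.

\bibitem{Littlestone} N.~Littlestone, Learning quickly when irrelevant attributes abound:
a new linear-threshold algorithm, \emph{Machine Learning} 2 (1988), 285--318.

\bibitem{MSS} A.~W. Marcus, D.~A. Spielman and N.~Srivastava, Interlacing families II:
mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.}
182 (2015), 327--350.

\bibitem{MW} B.~Mohar and H.~Wu, Triangle-free subgraphs with large fractional chromatic
number, \emph{Combin. Probab. Comput.} 31 (2022), 136--143.

\bibitem{NW} T.~Nguyen and B.~Walczak, On the solution to the Erd\H os--Hajnal problem on
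high-girth high-chromatic subgraphs, arXiv:2609.40192, 2026.

\bibitem{OpenAI} OpenAI, manuscript, 2026, Chapter~9, Theorem~1.1. Cited here as stated
and presented in~\cite{Steiner}.

\bibitem{Rodl} V.~R\"odl, On the chromatic number of subgraphs of a given graph,
\emph{Proc. Amer. Math. Soc.} 64 (1977), 370--371.

\bibitem{Steiner} R.~Steiner, Locally bipartite subgraphs via multicolor Ramsey numbers,
arXiv:2608.02522, 2026.

\end{thebibliography}
\end{document}
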